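# Spectral rigidity of the CR sphere and of Heisenberg Bieberbach manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension except five, a closed strictly pseudoconvex pseudohermitian manifold whose sub-Laplacian has the spectrum of a Sasakian space form is itself a Sasakian space form. Nothing is assumed about its curvature, torsion, topology or embeddability. In these dimensions the spectrum therefore determines the standard CR sphere and detects flatness. It also determines each three-dimensional Heisenberg Bieberbach manifold. The proof turns the integrality of the multiplicities in individual Landau levels into curvature identities.

## 1. Results

A *pseudohermitian manifold* will be a closed connected strictly pseudoconvex CR manifold $M^{2n+1}$ with a contact form $\theta$. Let $T$ be the Reeb field, $\phi_t$ its flow, and $D=-iT$. In a frame $Z_\alpha$ with $d\theta=i\sum\theta^\alpha\wedge\theta^{\bar\alpha}$, the sub-Laplacian is defined by
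$$\langle\Delta u,u\rangle=\int_M\sum_\alpha\big(|Z_\alpha u|^2+|\bar Z_\alpha u|^2\big),$$
with volume form $\theta\wedge d\theta^n/n!$. Two manifolds are *isospectral* if their sub-Laplacians have the same eigenvalues with multiplicity.

Write $R,E,S,A$ for the Webster scalar curvature, trace-free Ricci tensor, Chern tensor and torsion. A *Sasakian space form* has $E=S=A=0$ and constant $R=2n(n+1)\kappa$. It is a quotient of the sphere if $\kappa>0$, of the Heisenberg group if $\kappa=0$, and of a line bundle over the complex ball if $\kappa<0$ [T1]. Those with $\kappa=0$ are the Heisenberg Bieberbach manifolds.

**Theorem A.** *Let $M$ be a pseudohermitian manifold isospectral to a Sasakian space form $M_0^{2n+1}$.*

1. *If $n\ne2$, then $M$ is a Sasakian space form with the same dimension, volume and $\kappa$.*
2. *If $n=2$, then $M$ is spherical, has the same constant scalar curvature as $M_0$, and has periodic Reeb flow. If moreover $M$ is Sasakian and $\kappa\neq0$, then $M$ is a space form.*

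A nontrivial quotient of the sphere has smaller volume, so we obtain the following.

**Corollary B.** *For $n\neq2$, a pseudohermitian manifold isospectral to the standard $S^{2n+1}$ is isomorphic to it.*

**Theorem C.** *A pseudohermitian manifold isospectral to a three-dimensional Heisenberg Bieberbach manifold $M_0$ is isomorphic to $M_0$ or to its conjugate $(M_0,T^{0,1},-\theta)$.*

Conjugate structures have the same sub-Laplacian, so Theorem C is optimal. I have not proved the full conclusion of Theorem A in dimension five, where the heat coefficients used in the last step vanish.

**Previous work.** Folland [Fo] computed the spectra of Heisenberg nilmanifolds. Suzuki and Takeuchi [ST] classified the three-dimensional Heisenberg Bieberbach manifolds and computed the joint spectrum of $\Delta$ and $D$ on them. The known inverse results are of three kinds:

- Heat invariants give integrated quantities such as the volume and the total scalar curvature [BGS, St].
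- More is known within special classes: some lens spaces, for the Kohn Laplacian [F+], and K-contact three-manifolds [Bel].
- Obata-type theorems characterize the sphere under a pointwise curvature bound [LW].

To my knowledge, no space form in any dimension was known to be spectrally determined among all pseudohermitian manifolds. The Riemannian analogue of Corollary B is Tanno's theorem in dimensions at most six [T2]. As far as I know it is open in higher dimensions.

**Method.** The spectrum of $\Delta$ splits into Landau levels indexed by $q=2k+n$. On a space form, suitably normalized, the eigenvalues in level $q$ are divisible by $q$. A positivity argument transfers this divisibility to $M$ for infinitely many levels. Since multiplicities are integers, a certain curvature integral, which is a rational function of $q$, must then be a polynomial. Its leading polar coefficient at $q=0$ is a sum of squares, and this forces $S=0$ and constant $R$. A heat coefficient then removes $E$ and $A$. Dimension three needs a separate computation.

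Landau projections for contact sub-Laplacians appear in [CdV, Ben]. The polynomial behaviour of multiplicities for periodic flows goes back to Colin de Verdière and to Boutet de Monvel and Guillemin [BdMG].

## 2. Background

Let $L=\Delta+c$ with $c\in\mathbb R$, and let $u_i$ be a real orthonormal eigenbasis with eigenvalues $\lambda_i$. Put $\Lambda=\max(L,1)$ and
$$q=q_k=2k+n,\qquad d_k=\tbinom{k+n-1}{n-1},\qquad v=(2\pi)^{-n-1}\operatorname{Vol}M.$$
The sign $\equiv$ means equality modulo smoothing operators. We use four standard facts about the Heisenberg calculus $\Psi^m$.

**(B1) Symbols** [BG, P1, Tay]. An operator $P\in\Psi^m$ has order $m$ in the Sobolev scale of $\Lambda^{1/2}$. Its principal symbol is multiplicative and is determined by its images $\sigma^\pm(P)$ in the two Schrödinger representations. Every smooth family of operators with Schwartz-class kernels occurs as such an image. An operator whose symbol is invertible in all nontrivial irreducible representations has a parametrix.

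We have $\sigma^\pm(D)=\pm1$ in order two, and $\sigma^\pm(L)=H$, the harmonic oscillator with eigenvalues $q_k$ of multiplicity $d_k$. The Reeb flow preserves the calculus, and $[D,\Psi^m]\subset\Psi^m$.

**(B2) Residues** [P1, P2]. The kernel of $P\Lambda^{-z}$ is entire in $z$ off the diagonal, and its trace is meromorphic. The functional $\operatorname{Res}P=\operatorname{res}_{z=0}\operatorname{Tr}(P\Lambda^{-z})$ is a trace. It is independent of $\Lambda$ and is the integral of a local density. For $P\in\Psi^0$,
$$\operatorname{Res}(P\Lambda^{-n-1})=(2\pi)^{-n-1}\int_M\sum_\pm\operatorname{tr}\big(\sigma^\pm(P)H^{-n-1}\big).\tag{2.1}$$
In particular, the spectrum determines the dimension and volume.

**(B3) Heat kernel** [BGS, CHT]. One has $\operatorname{Tr}e^{-tL}\sim\sum_j a_jt^{j-n-1}$. Take coordinates $(y,\tau)$ centred at a point, with $\partial_y$ horizontal there. Then $t^{n+1}e^{-tL}((\sqrt t\,y,t\tau),0)$ has a uniform expansion in powers of $\sqrt t$ with Schwartz coefficients.

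**(B4) Locality** [BGS, JL]. Give curvature, torsion, $c$ and $\nabla_T$ weight two, and horizontal derivatives weight one. In normal coordinates at $x$, the Taylor coefficients of the parallel frame are universal polynomials in curvature, torsion and their derivatives at $x$. Symbolic constructions use only differentiation and fixed operations on the model group. Hence, at $x$, the term $j$ steps below the top in a symbol constructed from $L$ and $D$ is a universal polynomial of weight $j$. By invariant theory, residue densities and heat coefficients are linear combinations of complete contractions.

In weight four the linear terms are divergences. The integrands are therefore combinations of
$$|S|^2,\quad |E|^2,\quad |A|^2,\quad R^2,\quad cR,\quad c^2.\tag{2.2}$$

Finally, fix an ultrafilter converging to $z=n+1$ from above, and put
$$\omega(P)=\lim\operatorname{Tr}(P\Lambda^{-z})/\operatorname{Tr}\Lambda^{-z}.$$
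This is a state on the bounded operators which vanishes on compact operators. The number $\omega(f(L))$ depends only on the spectrum. By (2.1),
$$P\in\Psi^0,\quad\omega(P^*P)=0\quad\Longrightarrow\quad P\in\Psi^{-1}.\tag{2.3}$$

## 3. Landau levels

Let $\mathbf p$ be the symbol equal to the projection onto $\ker(H-q)$ in the $+$ representation and to zero in the $-$ representation.

**Lemma 3.1.** *There is a self-adjoint $\Pi=\Pi_k\in\Psi^0$ with symbol $\mathbf p$ such that $\Pi^2\equiv\Pi$ and $[L,\Pi]\equiv0$. It is unique modulo smoothing operators, (B4) applies to it, and $(L-qD)\Pi\in\Psi^0$.*

*Proof.* Put $\mathbf p'=1-\mathbf p$. Suppose that $\Pi^2-\Pi\in\Psi^{-j}$ and $[L,\Pi]\in\Psi^{2-j}$, with symbols $e$ and $y$. Then $[\mathbf p,e]=0$ and $[H,e]=\mathbf py\mathbf p-\mathbf p'y\mathbf p'$. With $G=(H-q)^{-1}\mathbf p'$ in the $+$ representation, set
$$x=-\mathbf pe\mathbf p+\mathbf p'e\mathbf p'-Gy\mathbf p+\mathbf pyG.$$
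The last two terms have Schwartz-class kernels, so $x$ is a symbol. It satisfies $\mathbf px+x\mathbf p-x=-e$ and $[H,x]=-y$. Adding an operator of order $-j$ with symbol $x$ improves both errors. Asymptotic summation gives $\Pi$.

The leading symbol of the difference of two solutions is off-diagonal for $\mathbf p$ and commutes with $H$, so it vanishes. This gives uniqueness, and hence $\Pi^*\equiv\Pi$. It also lets us run the recursion in normal coordinates at any point, so (B4) applies.

The order-two symbol of $(L-qD)\Pi$ is zero. The next term has weight one, and there are no polynomials of weight one. ∎

The complex conjugate $\bar\Pi_k$ has the two representations interchanged. The leading symbol of $\Pi\bar\Pi\equiv\Pi(\Pi\bar\Pi)\bar\Pi$ vanishes in both, so $\Pi\bar\Pi\equiv0$. By (2.1), the numbers $w_k=2\omega(\Pi_k)$ depend only on $n$ and $k$, and they sum to $1$. The Cauchy–Schwarz inequality and the reality of the $u_i$ give, for bounded $f$,
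$$\omega(f(L))=2\sum_k\omega(\Pi_kf(L)).\tag{3.1}$$

**Lemma 3.2.**

1. *If $\phi_{qt_0}$ has no fixed point, then the distribution $\operatorname{Tr}(\Pi e^{-itL})$ is smooth near $t_0$, and $\omega(\Pi e^{-it_0L})=0$.*
2. *If $K=\Pi(e^{-itL}-1)$ satisfies $\omega(K^*K)=0$, then $\phi_{qt}=\mathrm{id}$ and $K\in\Psi^{-1}$.*

*Proof.* Let $B=\Pi(L-qD)\in\Psi^0$ and $B_t=e^{itqD}Be^{-itqD}$. We solve $U'\equiv-iB_tU$, $U(0)=1$, in $\Psi^0$. Since $B\equiv\Pi B$, the symbols of $B_t$ have Schwartz-class kernels. The Dyson series therefore solves the principal equation in the class $1+\text{Schwartz}$. Duhamel's formula solves the lower-order equations.

The derivative of $e^{itL}\Pi e^{-itqD}U(t)$ is smoothing. Hence
$$\Pi e^{-itL}\equiv e^{-itqD}\tilde U(t)\tag{3.2}$$
for a smooth family $\tilde U(t)\in\Psi^0$, with errors smooth in $t$. The operator $e^{-itqD}$ is pullback by $\phi_{-qt}$. Pseudolocality and (B2) now prove (1).

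They also give $\omega(\chi\Pi e^{-itL})=0$ for a smooth $\chi\ge0$ supported away from the fixed points of $\phi_{qt}$. In (2) we have $\omega(\chi K)=0$, so $\omega(\chi\Pi)=0$ and $\chi=0$. Thus $\phi_{qt}=\mathrm{id}$. Then $K\in\Psi^0$ by (3.2), and (2.3) applies. ∎

The next lemma identifies $\Pi$ in examples.

**Lemma 3.3.** *Let a torus act by automorphisms with generators $Y_j$, and suppose $r=(-\sum Y_j^2)^{1/2}$ satisfies $r^2-D^2\in\Psi^2$. Suppose that in each region $\lambda\le Cr$ the joint eigenvalues of $(L,r)$ satisfy $\min_j|\lambda-q_jr|=O(1)$. Let $C_k$ be the joint spectral projection onto $|\lambda-qr|<r$. Then $\Pi+\bar\Pi\equiv C_k$. If $r=|D|$, then $\Pi\equiv C_k1_{D>0}$.*

*Proof.* By uniqueness we may average $\Pi$ over the torus. Put $P=\Pi+\bar\Pi$. The gaps between clusters and $[L,P]\equiv0$ give $[C_k,P]\equiv0$. An operator that gains derivatives and is idempotent modulo smoothing is smoothing. It therefore suffices to show that $(1-C_k)P$ and $(1-P)C_k$ gain derivatives.

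Lemma 3.1 gives $(L^2-q^2r^2)P\in\Psi^2$. Off the cluster, $|\lambda^2-q^2r^2|\ge\lambda^2/(q+1)$ for $\lambda>0$. So the first operator gains two derivatives.

The operator $L^2-q^2r^2+L^2P\in\Psi^4$ has invertible symbol. Its product with $(1-P)C_k$ is $(1-P)(L^2-q^2r^2)C_k$ modulo smoothing, which has order two. So the second operator also gains two derivatives.

The last assertion follows in the same way, because $1_{D\le0}\Pi$ gains derivatives. ∎

We will use the following form of the decomposition of $L^2(S^{2a+1})$ into bigraded spherical harmonics. On $\mathbb{CP}^a$ with holomorphic sectional curvature $4\kappa$, the magnetic Laplacian with field strength $r$ has, for $q=2k+a$, the eigenvalue
$$qr+\kappa(q^2-a^2).\tag{3.3}$$
Its multiplicity per unit volume is
$$(2\pi)^{-a}\tbinom{k+a-1}{a-1}(r+2\kappa q)\prod_{i=1}^{a-1}\big(r+\kappa(q+2i-a)\big).\tag{3.4}$$

**Lemma 3.4.** *A Sasakian space form has periodic Reeb flow. After a constant rescaling of $\theta$, the operator $L=\Delta+\kappa n^2$ satisfies $\Pi_k(e^{-2\pi iL/q_k}-1)\equiv0$ for all $k$.*

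*Proof.* Periodicity is clear for $\kappa>0$. For $\kappa=0$, the translation subgroup is a lattice by Auslander's theorem, and a lattice meets the centre. For $\kappa<0$, the closure of the Reeb flow is a torus whose generators induce transverse Killing fields. These vanish by Bochner's formula, so the torus is a circle (see [BoG, §8.1]).

On the quotient orbifold, the Ricci form divided by $2\pi$ and $d\theta$ divided by the period both represent rational classes. The Ricci form is $2(n+1)\kappa\,d\theta$. We can thus rescale so that $\kappa\in\mathbb Z$ and $D$ has integer spectrum.

It remains to show that $L\Pi\equiv q(D+\kappa q)\Pi$. On spheres this follows from Lemma 3.3 and (3.3). By (B4), each term of the symbol of the difference is a polynomial in $\kappa$. It vanishes for $\kappa>0$, and hence for all $\kappa$. ∎

## 4. Integrality

**Lemma 4.1.** *Let $\mu(m)$, $m\geq1$, be integers of polynomial growth. If $F(t)=\sum\mu(m)e^{-imt}$ is smooth off $(2\pi/b)\mathbb Z$, with $b\in\mathbb N$, then $\mu$ is eventually a polynomial on each residue class modulo $b$.*

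*Proof.* The argument is in the spirit of the theorems of Pólya–Carlson and Salem. Put $\nabla\mu(m)=\mu(m+b)-\mu(m)$. Split $F$ into a smooth function and a distribution of some order $a$ supported where $|e^{ibt}-1|<1/4$. Pairing with $(e^{ibt}-1)^le^{imt}$ gives, for every $j$,
$$|\nabla^l\mu(m)|\le C(m+l)^a4^{-l}+C_j2^lm^{-j}.$$
Take $X$ large, $l=\lceil(a+1)\log_2X\rceil$ and $m\in[X,4X]$. The integer $\nabla^l\mu(m)$ then has modulus less than $1$, so it vanishes. On each residue class in this interval, $\mu$ is a polynomial of degree $O(\log X)$. The polynomials for $X$ and $2X$ agree at more points than their degrees, so they coincide. ∎

For $n\ge2$ define
$$b_k=q^{n-1}\operatorname{Res}(\Pi_k\Lambda^{1-n}).$$

**Proposition 4.2.** *Let $M$ be isospectral to a space form $M_0$. Rescale both as in Lemma 3.4, and take $c=\kappa n^2$. Then on $M$:*

1. *the Reeb flow is periodic;*
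2. *$\operatorname{Res}(\Pi_k\Delta)=0$ for every $k$;*
3. *if $n\ge2$, there is an integer $Q\geq 1$ such that $Qb_k\in\mathbb Z$ for infinitely many $k$.*

*Proof.* **Periodicity.** Let $f_j$ be the indicator function of $\{\lambda:|\lambda|^j|e^{-2\pi i\lambda}-1|>1\}$. On $M_0$, Lemma 3.4 shows that every $\Pi_kf_j(L)$ is compact. By (3.1), $\omega(f_j(L))=0$ on $M_0$, and therefore on $M$.

On $M$ put $K=\Pi_k(e^{-2\pi iL}-1)$. The operator $K\Lambda^{j/2}(1-f_{j+1}(L))$ is compact. So whenever $K_j=K\Lambda^{j/2}$ is bounded, $\omega(K_j^*K_j)=0$. For $j=0$, Lemma 3.2 gives $\phi_{2\pi q}=\mathrm{id}$ and $K\in\Psi^{-1}$. Induction using (2.3) gives $K\equiv0$.

A circle action on a closed manifold has finitely many isotropy groups. Choose $N\in\mathbb N$ so that all Reeb periods of $M$ and $M_0$ lie in $(2\pi/N)\mathbb Z$.

**Multiplicities.** Since $K\equiv0$, we have $\|\Pi u_i\|\operatorname{dist}(\lambda_i,\mathbb Z)=O(\lambda_i^{-\infty})$. Let $P_m$ be the spectral projection of $L$ onto $[m-\frac12,m+\frac12)$. This estimate and $[L,\Pi]\equiv0$ give $\|[P_m,\Pi]\|=O(m^{-\infty})$. Hence $P_m\Pi P_m$ is within $O(m^{-\infty})$ of a projection, whose rank we call $\mu_k(m)$. It follows that
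$$\operatorname{Tr}(\Pi e^{-itL})-\sum_m\mu_k(m)e^{-imt}\ \text{ is smooth},$$
$$\operatorname{Tr}(\Pi\Lambda^{-z})-\sum_m\mu_k(m)m^{-z}\ \text{ is entire}.$$
By Lemmas 3.2 and 4.1, $\mu_k$ is eventually polynomial on the residue classes modulo $Nq$. Weyl's law bounds the degrees by $n$. So $\operatorname{Tr}(\Pi\Lambda^{-z})$ has poles only at $z=1,\dots,n+1$. Regularity at $0$ and $-1$ proves (2).

**Divisibility.** Let $p\nmid N$ be prime, and put $K_{k,p}=\Pi_k(e^{-2\pi iL/p}-1)$. If $p\nmid q_k$, then $2\pi q_k/p$ is not a Reeb period. By (3.1) and Lemma 3.2, on either manifold,
$$\sum_{k:\,p\mid q_k}\omega(K_{k,p}^*K_{k,p})=\sum_{k:\,p\mid q_k}w_k-\operatorname{Re}\omega(e^{-2\pi iL/p}).$$
The right side is a spectral invariant. The left side vanishes on $M_0$, so each of its nonnegative terms vanishes on $M$. Thus $K_{k,p}\in\Psi^{-1}$ when $p\mid q_k$, and $\|K_{k,p}P_m\|\to0$. Consequently $\mu_k(m)=0$ for all large $m$ not divisible by $p$.

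For each large prime $p$, choose $k$ with $q_k\in\{p,2p\}$. Lemmas 3.2 and 4.1 show that $y\mapsto\mu_k(py)$ is eventually polynomial on the residue classes modulo $2N$. This modulus is independent of $p$. The values are integers, so the coefficients lie in $(n!(2N)^n)^{-1}\mathbb Z$. Finally, $b_k$ is $(q/p)^{n-1}$ times the mean, over the residue classes, of the coefficient of $y^{n-2}$. This proves (3) with $Q=n!(2N)^{n+1}$. ∎

## 5. The dependence of $b_k$ on $k$

By (B4),
$$b_k=(2\pi)^{-n-1}d_k\int_MB_q,$$
where $B_q$ is a universal combination of the six terms (2.2). We determine its coefficients on homogeneous examples to which Lemma 3.3 applies.

In each example, the $k$th cluster consists of two copies of $d_k$ branches
$$\lambda=qr+V+W/r+O(r^{-2}).$$
A branch has mean density of states $v(r^n+e_1r^{n-1}+e_2r^{n-2}+\cdots)\,dr$. More precisely, $r$ runs either through an arithmetic progression with polynomial multiplicity, or through the lengths of vectors in a lattice. Expanding $\lambda^{-z}$ at $z=n-1$ gives
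$$B_q=\Big\langle\binom n2\frac{V^2}{q^2}-(n-1)\frac{W+e_1V}{q}+e_2\Big\rangle,\tag{5.1}$$
where the brackets denote the average over branches. This is the coefficient of $y^{n-2}$ in the averaged density, divided by $v$, in the variable $y=\lambda/q$.

**Spheres.** Here $V=c+\kappa(q^2-n^2)$ and $W=0$, and the density is given by (3.4). When $c=\kappa n^2$,
$$B_q=-\tbinom n3\kappa^2.\tag{5.2}$$

**Products.** Take a circle bundle over $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$, with positive rational curvatures $4\kappa_1,4\kappa_2$. Then $A=0$ and $R=4\kappa_1+2n(n-1)\kappa_2$. The quantities $|E|^2$ and $|S|^2$ are positive multiples of $(2\kappa_1-n\kappa_2)^2$ and $(\kappa_1+\kappa_2)^2$ respectively (for the latter, see [Br]).

Write $k=k'+k''$, $q'=2k'+1$ and $q''=q-q'$. By (3.3),
$$V=c+\kappa_1(q'^2-1)+\kappa_2\big(q''^2-(n-1)^2\big),\qquad W=0.$$
The density is a product of two expressions (3.4). The branch weights are $\binom{k''+n-2}{n-2}$, so Vandermonde's identity gives
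$$\Big\langle\binom{k'}j\Big\rangle=\frac{k(k-1)\cdots(k-j+1)}{n(n+1)\cdots(n+j-1)}.$$
All moments of $q'$ are therefore polynomials in $q$. In particular,
$$\langle q'^2\rangle=\frac{2q^2-n(n-1)}{n(n+1)},\qquad \langle q'^4\rangle\big|_{q=0}=\frac{(n-1)(5n-3)}{(n+1)(n+3)}.$$
Substitution gives
$$\langle V^2\rangle\big|_{q=0}=\Big(c-\frac{nR}{2(n+1)}\Big)^2+\frac{4n^2(n-1)}{(n+1)^2(n+3)}(\kappa_1+\kappa_2)^2.\tag{5.3}$$

All these identities are polynomial in $(\kappa_1,\kappa_2,c)$. We may therefore evaluate them at $(-1,1,n(n-2))$, where $S=0$. There $V=q(q''-q')$, and the density in $y$, divided by $v$, is
$$(y^2-q^2)\prod_{i=1}^{n-2}(y+q'+2i-n+1).$$
Thus $B_q=-q^2+\binom{n-2}2\langle q'^2\rangle-\binom{n-1}3$. The space form with $\kappa=(n-2)/n$ has the same $R$ and $c$. Subtracting (5.2) isolates the $|E|^2$ term:
$$B^E_q=-\frac{2(n-1)}{3n(n+1)}\big[9q^2+(n-2)(n^2-3n-1)\big].\tag{5.4}$$

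**Unit tangent bundles.** Consider the unit tangent bundle of a Riemannian $(n+1)$-manifold of constant curvature $\delta\in\{0,1\}$. Let $e^0,\dots,e^n$ be the tautological coframe and $\eta_a{}^b$ the Levi-Civita forms. Put $\theta=e^0$ and $\theta^j=(\eta_0{}^j+ie^j)/\sqrt2$. The structure equations give $d\theta=i\sum\theta^j\wedge\theta^{\bar j}$ and
$$d\theta^j=\sum_l\theta^l\wedge\eta_l{}^j+\tfrac i2(1+\delta)\,\theta\wedge\theta^j+\tfrac i2(1-\delta)\,\theta\wedge\theta^{\bar j}.$$
So $|A|^2=n(1-\delta)^2/4$. Differentiating the connection forms shows that the Webster curvature tensor is $1+\delta$ times a fixed tensor.

Call the bundle over a flat torus the *tube*. Call the bundle over the unit sphere, with $\theta$ replaced by $2\theta$, the *Stiefel example*. They have the same curvature tensor, and only the tube has torsion.

On the Fourier mode $e^{i\xi\cdot x}$ of the tube, $\Delta=\Delta_{S^n}+r^2\sin^2\vartheta$. Here $r=|\xi|$ and $\vartheta$ is the angle from $\xi$. At each of the two wells, the branches correspond to harmonic polynomials on $\mathbb R^n$ of degrees $l=k,k-2,\dots$. Put $\nu=l+n/2-1$. The radial operator is the oblate spheroidal operator of order $\nu$, shifted by $-n(n-2)/4$. Its harmonic approximation [DLMF, §30.9(ii)], whose coefficients are polynomial in $q$ and $\nu$, gives
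$$V=c-\frac{q^2+n^2}8+\frac{l(l+n-2)}2,\qquad W=-\frac q{16}\Big(\frac{q^2}4+1-\nu^2\Big).\tag{5.5}$$
Also $e_1=e_2=0$.

The Stiefel example is $SO(n+2)/SO(n)$. In the representation of highest weight $(a,l,0,\dots)$, the $SO(n)$-fixed vectors have circle weights $a-l,a-l-2,\dots,l-a$. (For $n=2$, include both signs of the second entry.) The weight $m=2r=a-k$ has $\Delta$-eigenvalue
$$\tfrac12\big(a(a+n)+l(l+n-2)-m^2\big).$$
Hence $\lambda=q\tilde r+V$, where $\tilde r=r+q/4$ and $V$ is as in (5.5). Weyl's dimension formula gives the density, divided by $v$, as
$$\tilde r^n-\tfrac14\Big(\nu^2+\tfrac14\tbinom{n-2}3\Big)\tilde r^{n-2}+\cdots.$$

Taking the trace of the $SO(n)$ Casimir operator on monomials of degree $k$ gives $\langle l(l+n-2)\rangle=\frac{n-1}{n+1}k(k+n)$. Equivalently,
$$\langle\nu^2\rangle=\frac{(n-1)q^2-2n^2+4}{4(n+1)}.$$
Subtracting the Stiefel example from the tube isolates the $|A|^2$ term:
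$$\begin{aligned}B^A_q&=\frac{n-1}{16}\Big(\frac{q^2}4+1-\langle\nu^2\rangle\Big)+\frac{\langle\nu^2\rangle}4+\frac1{16}\binom{n-2}3\\&=\frac{n-1}{96(n+1)}\big[9q^2+n(n-2)^2\big].\end{aligned}\tag{5.6}$$

The spheres determine the coefficients of $R^2,cR,c^2$. The products then determine those of $|S|^2,|E|^2$, and (5.6) determines that of $|A|^2$. By (5.1) and (5.3), $q^2B_q$ is a polynomial in $q$, and for some $s_n>0$,
$$q^2B_q\big|_{q=0}=\binom n2\Big[\Big(c-\frac{nR}{2(n+1)}\Big)^2+s_n|S|^2\Big].\tag{5.7}$$

**Proposition 5.1.** *If $n\ge2$ and $M$ is isospectral to a space form, then $S=0$ and $R=2n(n+1)\kappa$.*

*Proof.* The number $b_k$ is a rational function of $k$ with values in $Q^{-1}\mathbb Z$ at infinitely many integers. By interpolation it has rational coefficients. Its polynomial part then has bounded denominators at integers. The remaining part tends to zero and has bounded denominators at infinitely many integers, so it is zero. Thus $b_k$ is a polynomial in $q$.

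The polynomial $d_k$ has only simple roots. It cannot cancel a double pole at $q=0$, so the integral of (5.7) vanishes. ∎

This proves Theorem A(2) except for its last sentence. In the Sasakian case, the transverse Kähler metric is Bochner-flat with constant scalar curvature. It is therefore locally a complex space form or a product of two with opposite curvatures [Br]. For $n=2$ such a product has $R=0$, which completes the proof of A(2).

## 6. The second heat coefficient

The coefficient $a_2$ is also the integral of a universal combination of (2.2). For each example in §5 define, for $s>0$,
$$\alpha(s)=\sum_kd_ke^{-qs}\big\langle\tfrac12V^2s^n-(W+e_1V)s^{n-1}+e_2s^{n-2}\big\rangle,$$
and extend $\alpha$ evenly.

**Lemma 6.1.** *The function $\alpha$ is a Schwartz function divided by a power of $s$, and $a_2=v\,\mathrm{f.p.}\!\int_{\mathbb R}\alpha$, where f.p. is the Hadamard finite part.*

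*Proof.* For even $\chi\in C_c^\infty(\mathbb R)$, let $a(\chi)$ be the coefficient of $t^{1-n}$ in $\operatorname{Tr}(\chi(tr)e^{-tL})$. By Fourier inversion, $\chi(tr)$ is an average of torus translations by $tw$, with a Schwartz weight in $w$.

At a given point write $w=(w',\tau)$, with $\tau$ in the Reeb direction. The horizontal component $w'$ occurs only for the tube. In the rescaled coordinates of (B3) the displacement is $(\sqrt t\,w',\tau)$. Taylor expansion in the first variable gives coefficients that are polynomial in $w'$ and Schwartz in $\tau$. Powers of $w'$ become transverse derivatives of the radial function $\chi(|\xi|)$ along an axis. Hence
$$a(\chi)=\sum_{j}\int_{\mathbb R}h_j(s)\,(s^{-1}\partial_s)^j\chi(s)\,ds,\qquad a_2=\int_{\mathbb R}h_0,$$
for finitely many even Schwartz functions $h_j$.

If $\chi$ vanishes near $0$, the eigenvalue expansions and Poisson summation give $a(\chi)=v\int\alpha\chi$. The termwise summation is justified as follows. For $k\le r^\varepsilon$ the remainders grow polynomially in $k$; this is explicit except for the tube, where it follows from [Sj]. The higher eigenvalues contribute $O(t^\infty)$.

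Comparing the two formulas, $v\alpha-h_0$ is the derivative of a Schwartz function divided by a power of $s$. The finite part of its integral is zero. ∎

We have $\sum d_ke^{-qs}=(2\sinh s)^{-n}$, and multiplication by $q$ acts on this sum as $-\partial_s$. When the averages in $\alpha$ are polynomials in $q$, the function $\alpha$ is meromorphic. Its Laurent series is even by Lemma 6.1, so the finite part equals the integral over $\mathbb R+i$.

If in addition $q^2$ divides $\langle V^2\rangle$ and $q$ divides $\langle W+e_1V\rangle$, integration by parts gives
$$a_2/v=\int_{\mathbb R+i}s^{n-2}\,B_{-\partial_s}(2\sinh s)^{-n}\,ds,\tag{6.1}$$
with $B_q$ as in (5.1). The same holds for a difference of two examples whose averages differ by such polynomials. Both differences used in (5.4) and (5.6) are of this kind.

**Proposition 6.2.** *For $n\ge3$, the coefficients of $|E|^2$ and $|A|^2$ in $a_2$ are both negative.*

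*Proof.* Put $F=(s/\sinh s)^n$, $J_j=\int_{\mathbb R+i}Fs^{-j}\,ds$, and
$$h(s)=\frac{s\coth s-1}{s^2}=\sum_{j\ge1}\frac2{s^2+\pi^2j^2}.$$
Since $F'=-nshF$, integration by parts gives
$$J_2=-n\int_{\mathbb R}Fh,\qquad J:=9J_4+nJ_2=n\int_{\mathbb R}F\,\frac{1-3h}{s^2}.$$
On the real line,
$$0<\frac{1-3h}{s^2}=\sum_{j\geq1}\frac6{\pi^2j^2(s^2+\pi^2j^2)}<h.$$
So $0<J<-J_2$. Inserting (5.4) and (5.6) in (6.1) shows that the two coefficients are positive multiples of
$$-(n-2)\big[(n-3)J-J_2\big]\qquad\text{and}\qquad(n-2)\big[(n-3)J+nJ_2\big].$$
Both are negative for $n\ge3$. ∎

**Proof of Theorem A for $n\ge3$.** By Proposition 5.1, $M$ and $M_0$ have $S=0$ and the same constant $R$. They also have the same volume and the same $a_2$. Proposition 6.2 forces $E=A=0$. ∎

## 7. Dimension three

Let $n=1$, and let $M$ be isospectral to a space form.

### Constant scalar curvature

On the sphere with $c=R/4$, (3.3) and (3.4) show that $\sum\lambda_i^{-z}=\kappa^{-z}\zeta_o(z)\zeta_o(z-1)$, where $\zeta_o(z)=(1-2^{-z})\zeta(z)$. Since $\zeta_o(0)=0$, we get $a_1=a_2=0$.

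The tube has $R=1/2$ and $|A|^2=1/4$. With $c=R/4$ it has $V=-q^2/8$, and (6.1) gives $a_2=0$.

The heat trace depends on $c$ through the factor $e^{-tc}$. These two examples therefore show that, on every three-manifold, $a_2$ is a positive multiple of $\int(c-R/4)^2$. Taking $c=\kappa$ gives $R=4\kappa$ on $M$.

### A residue of weight six

Put
$$I_1=\int R|A_{11}|^2,\qquad I_2=\int|A_{11,\bar1}|^2,\qquad I_3=\int|A_{11,1}|^2.$$
The residue $\operatorname{Res}(\Pi_k\Delta)$ has weight six. We write $\nabla_T$ as a commutator and integrate by parts. Then (B4) gives, on any three-manifold,
$$-288\cdot4\pi^2\operatorname{Res}(\Pi_k\Delta)=x_kI_1+y_kI_2+z_kI_3+\mathcal R_k.\tag{7.1}$$
Here $\mathcal R_k$ is a combination of the integrals of $R^3$, $|R_{,1}|^2$, $R_{,\bar1}A_{11,\bar1}$ and the conjugate of the last. The residue vanishes on the sphere, so $R^3$ does not occur.

On the tube, $I_1=\operatorname{Vol}/8$ and all the other terms vanish. The residue is $v$ times the coefficient of $r^{-2}$ in Mathieu's expansion [DLMF, §28.8(i)]
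$$\lambda=qr-\frac{q^2+1}8-\frac{q^3+3q}{64r}-\frac{5q^4+34q^2+9}{1024r^2}+\cdots.$$
Thus
$$x_k=\tfrac94(5q^4+34q^2+9).\tag{7.2}$$

### A deformation of a nilmanifold

To find $y_k$ and $z_k$, take a Heisenberg nilmanifold with Reeb period $2\pi$ and invariant frame $Z$, so that $[Z,\bar Z]=D$. For $m>0$ let $\mathcal H_{m,k}$ be the space where $D=m$ and $\Delta=q_km$. It has dimension $vm$. The operators $\bar Z/\sqrt m$ and $-Z/\sqrt m$ are the annihilation and creation operators.

Choose $f_0\in\mathcal H_{1,0}$ with mean square $1$, and put $f_1=-Zf_0$. For $f=f_j$, $j\in\{0,1\}$, keep $\theta$ fixed and deform the CR structure to
$$Z_\varepsilon=(Z+\varepsilon f\bar Z)/\sqrt{1-\varepsilon^2|f|^2}.$$
The structure equations give
$$A_{11}=-\varepsilon Tf+O(\varepsilon^2),\qquad R=-\varepsilon(\bar Z^2f+Z^2\bar f)+O(\varepsilon^2).$$
Since $\bar Z^2f=0$, we have $R=O(\varepsilon^2)$. The $\varepsilon^2$ coefficient of the right side of (7.1) is therefore
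$$\big(jy_k+(j+1)z_k\big)\operatorname{Vol}.\tag{7.3}$$

We now compute the left side. The projection $\Pi$ can be chosen smoothly in $\varepsilon$. Its derivative is off-diagonal modulo smoothing, so the trace property gives $\operatorname{Res}(\dot\Pi\Delta)=0$ for all $\varepsilon$. Hence
$$\tfrac{d^2}{d\varepsilon^2}\operatorname{Res}(\Pi\Delta)=\operatorname{Res}(\Pi\ddot\Delta)+\operatorname{Res}(\dot\Pi\dot\Delta).$$
At $\varepsilon=0$ the first term vanishes, because $\ddot\Delta$ is differential and the symbol of $\Pi$ is exactly homogeneous. For the second term use $[\Delta,\dot\Pi]\equiv[\Pi,\dot\Delta]$. It follows that the $\varepsilon^2$ coefficient of the residue is the coefficient of $m^{-1}$, as $m\to\infty$, in
$$\sum_{u,u'}\frac{|\langle\dot\Delta u,u'\rangle|^2}{\lambda_u-\lambda_{u'}}.\tag{7.4}$$
Here $u$ runs over an orthonormal basis of $\mathcal H_{m,k}$, and $u'$ over orthonormal bases of the spaces $\mathcal H_{m\pm1,l}$ with $l\ne k$. We have $\dot\Delta=-2(G+G^*)$, where $G=\bar Zf\bar Z$.

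**Lemma 7.1.** *Let $d=k-l$. The squared Hilbert–Schmidt norm of the block $G:\mathcal H_{m,k}\to\mathcal H_{m+1,l}$ is $v\,g_j+O(m^{-\infty})$, where*
$$g_0=\frac{k!}{l!\,(d-2)!}\,\frac{m^{l+3}}{(m+1)^{k-2}},\qquad g_1=\frac{k!}{l!\,(d-1)!}\,\frac{m^{l+2}\big((d-1)m-l-1\big)^2}{(m+1)^{k-1}},$$
*and $g_j=0$ if $d<2-j$.*

*Proof.* For $u\in\mathcal H_{m,0}$ put $u_a=(-Z/\sqrt m)^au/\sqrt{a!}$, and define $f_b$ from $f_0$ in the same way. Let $\mathsf M_u$ be the linear map sending $x^ay^b/\sqrt{a!b!}$ to $u_af_b$. With $\eta=m/(m+1)$, substitute
$$x=\sqrt\eta\,X-\sqrt{1-\eta}\,Y,\qquad y=\sqrt{1-\eta}\,X+\sqrt\eta\,Y.$$
By Leibniz's rule, $\mathsf M_u$ intertwines $\partial_X$ and $X$ with the annihilation and creation operators on $\{D=m+1\}$. So $\mathsf M_u(X^aY^i/\sqrt{a!i!})$ lies in $\mathcal H_{m+1,a}$, and its norm is independent of $a$. Let $\gamma_i$ be the sum of these squared norms over an orthonormal basis of $u$'s. Then
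$$\sum_u\|u_af_0\|^2=\sum_i\tbinom ai\eta^{a-i}(1-\eta)^i\gamma_i.$$

The projection onto $\mathcal H_{m,a}$ is the periodization of a Laguerre–Gaussian kernel. Hence $\sum_u|u_a|^2$ is constant up to $O(m^{-\infty})$, and the left side is $vm+O(m^{-\infty})$. Induction on $a$ gives $\gamma_i=vm+O(m^{-\infty})$.

The two factors $\bar Z$ in $G$ contribute $mk$ and $(m+1)(l+1)$ to the squared norm. The remaining factor is the square of the coefficient of $X^{l+1}Y^i/\sqrt{(l+1)!\,i!}$ in $x^{k-1}y^j/\sqrt{(k-1)!}$, where $i=d-2+j$. The binomial theorem gives the stated formulas. ∎

The levels $l\ge k+6$ contribute $O(m^{-2})$ to (7.4). Indeed, for a unit vector $u\in\mathcal H_{m,k}$, Leibniz's rule gives $\|\bar Z^{k+6}G^*u\|=O(m^{2+k/2})$. The component of $G^*u$ in those levels therefore has norm $O(m^{-1})$.

Let $\rho_j(k,l)$ be the coefficient of $m^{-1}$ in $g_j/(2dm-2l-1)$ at infinity. It vanishes for $d>5$ and is unchanged by a translation of $m$. Comparing (7.3) and (7.4) gives
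$$jy_k+(j+1)z_k=1152\Big(\sum_{l>k}\rho_j(l,k)-\sum_{l<k}\rho_j(k,l)\Big).\tag{7.5}$$
Expanding the rational functions of Lemma 7.1 gives these values of $1152\,\rho_j(l+d,l)$:

| $j$ | $l$ | $d=1$ | $d=2$ | $d=3$ | $d=4$ | $d=5$ |
|---|---|---:|---:|---:|---:|---:|
| 0 | 0 | 0 | 9 | 992 | −3240 | 2304 |
| 0 | 1 | 0 | −675 | 10368 | −22680 | 13824 |
| 0 | 2 | 0 | −4914 | 48320 | −87480 | 48384 |
| 1 | 0 | 144 | −1827 | 11008 | −18360 | 9216 |
| 1 | 1 | 8064 | −27135 | 99072 | −128520 | 55296 |
| 1 | 2 | 66096 | −151578 | 440320 | −495720 | 193536 |

### Proof of Theorem A for $n=1$

On $M$ the scalar curvature is constant, so $\mathcal R_k=0$. The residues vanish by Proposition 4.2. For $k=0,1,2$, equations (7.1), (7.2) and (7.5) give
$$\begin{pmatrix}108&51&65\\1620&4959&837\\8964&37815&4301\end{pmatrix}\begin{pmatrix}I_1\\I_2\\I_3\end{pmatrix}=0.$$
The determinant is $108\cdot46080$, so $I_1=I_2=I_3=0$. If $R\neq0$, this gives $A=0$.

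If $R=0$, the horizontal derivatives of $A$ vanish, and commuting them gives $\nabla_TA=0$. The linearized Reeb flow on $\ker\theta$ satisfies $\nabla_TX=\operatorname{Tor}(T,X)$. In a parallel frame this equation has a constant matrix with eigenvalues $\pm|A_{11}|$. The Reeb flow is periodic by Proposition 4.2, so again $A=0$. ∎

## 8. Proof of Theorem C

By Theorem A, both manifolds are Heisenberg Bieberbach. We use the following results of [ST, §§4–8].

Such a manifold is a quotient, by a cyclic group of order $d\in\{1,2,3,4,6\}$, of a nilmanifold of degree $N$ over a torus of modulus $\tau$. Let $2\pi/\varepsilon$ be the Reeb period of that nilmanifold. The nonzero spectrum has two parts:

- the numbers $\varepsilon(2k+1)|m|$, for $m\in\mathbb Z\setminus0$ and $k\ge0$, with multiplicities $\mathfrak m_{m,k}=|m|N/d+O(1)$;
- the nonzero values on $\mathbb Z^2$ of
$$\mathcal Q(a,b)=\frac{2\pi\varepsilon}N\,\frac{|a+b\tau|^2}{\operatorname{Im}\tau},$$
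with multiplicities divided by $d$.

The data $\varepsilon,d,N$ and $\tau$ modulo $SL_2(\mathbb Z)$ determine the manifold, unless $d\in\{3,4,6\}$ and $d\mid N$. In that case there are two manifolds, with $\mathfrak m_{\pm1,0}=N/d-1$ and $\mathfrak m_{\pm1,0}=N/d$ respectively.

We recover these data from the spectrum. First, $\varepsilon$ is the largest number such that $\varepsilon\mathbb Z$ contains a density-one set of eigenvalues. Rescale so that $\varepsilon=1$.

The determinant $(2\pi/N)^2$ of $\mathcal Q$ is irrational. A binary form with rational values at three pairwise independent integer vectors is rational. So the nonzero vectors at which $\mathcal Q$ is rational fill $e\le2$ lattice lines. The sum of $e^{-t\lambda}$ over the irrational eigenvalues is therefore
$$\frac1d\Big(\sum_{w\in\mathbb Z^2}e^{-t\mathcal Q(w)}-\sum_{i=1}^e\sum_{a\in\mathbb Z}e^{-tc_ia^2}+e-1\Big)$$
for some $c_i>0$. By Poisson summation this equals
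$$\frac N{2dt}\sum_{w\in\mathbb Z^2}e^{-\pi^2\mathcal Q^*(w)/t},$$
where $\mathcal Q^*$ is the dual form, plus a constant and a series of terms $t^{-1/2}e^{-b/t}$ with constant coefficients.

The exponents form a discrete set, and the functions $t^{-a}e^{-b/t}$ have distinct orders as $t\to0$. Their coefficients can thus be read off successively. The spectrum determines $N/d$ and the theta series of $\mathcal Q^*$.

A positive binary form is determined by its theta series up to $GL_2(\mathbb Z)$. We therefore recover $N$, $d$, and $\tau$ up to $SL_2(\mathbb Z)$ and $\tau\mapsto-\bar\tau$. The last ambiguity is conjugation, realized on the Heisenberg group by $(z,t)\mapsto(\bar z,-t)$.

The second part of the spectrum is now known. After removing it, the multiplicity of the eigenvalue $1$ is $2\mathfrak m_{1,0}$, which separates the remaining pairs. ∎
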